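\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{remarks}[equation]{Remarks}
\newtheorem{example}[equation]{Example}
\newtheorem{examples}[equation]{Examples}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\FF}{\mathbf{F}_2}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\OO}{\mathrm{O}}
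\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\hd}{\mathrm{hd}_2}
\newcommand{\hr}{\mathrm{hr}}
\newcommand{\vcd}{\mathrm{vcd}}
\newcommand{\moins}{\smallsetminus}

\title[Proper actions: Dimension bounds]{Proper actions on reductive homogeneous spaces: Dimension bounds and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Clifford--Klein forms, pseudo-Riemannian space forms, homological dimension, Steenrod squares, Hurwitz--Radon numbers, Anosov representations}

\begin{document}

\begin{abstract}
By a theorem of Kobayashi, a discrete group acting properly on a reductive homogeneous space $G/H$ has dimension at most the rank of the normal bundle $N$ of the maximal compact orbit, with equality exactly for compact quotients. Most spaces have no compact quotient, and we ask how large their discontinuous groups can be. We prove that a nonzero Stiefel--Whitney class $w_j(N)$ lowers the bound on the mod $2$ homological dimension by $j$, for every torsion-free discrete group. In the other direction we construct Zariski dense groups of dimension $p-2q-1$ acting properly on the pseudo-Riemannian hyperbolic space $\Hyp^{p,q}$.

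Thus the largest dimension of a discontinuous group of $\Hyp^{p,q}$ is $p-O(q)$. We compute it exactly in infinitely many signatures, and obtain further applications to complex spheres and to Anosov representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Clifford--Klein form of a homogeneous space $G/H$ is its quotient by a discrete subgroup $\G<G$ acting properly. The basic examples are the complete pseudo-Riemannian manifolds of signature $(p,q)$ and curvature $-1$, which are modeled on the space $\Hyp^{p,q}$ of negative lines in $\RR^{p,q+1}$. When $H$ is noncompact, properness is a strong restriction. For instance, only finite groups act properly on $\Hyp^{p,q}$ when $p\leq q$ \cite{CM,Wolf}. Guichard and Wienhard \cite{GW} related the subject to Anosov representations: several of the known compact Clifford--Klein forms come from Anosov representations whose domain of discontinuity is empty. This relation was developed in \cite{GGKW,KT}.

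Let $G/H$ be reductive, let $K<G$ be a maximal compact subgroup such that $K_H=K\cap H$ is maximal compact in $H$, and let $N$ be the normal bundle of the compact orbit $K/K_H$ in $G/H$. Denote by $d$ the rank of $N$. Kobayashi \cite{Kob89} proved that a torsion-free group acting properly on $G/H$ has cohomological dimension at most $d$, with equality if and only if the quotient is compact. For $\Hyp^{p,q}$ one has $d=p$. Kobayashi's space form conjecture \cite{Kob01} predicts that, for $p,q\geq 1$, equality occurs only in the signatures $(2n,1)$, $(4n,3)$ and $(8,7)$.

Many obstructions to equality are known, see \cite{Kulkarni,Benoist} and the references in \cite{KMT}. Kassel, Morita and Tholozan \cite{KMT} recently showed that it forces the sphere bundle of $N$ to be fiber-homotopically trivial, and the first signature which their theorem leaves open, $(4,2)$, was excluded in \cite{H42}. Each such result lowers Kobayashi's bound by one. In this article we ask by how much the bound really fails, that is, how large a discontinuous group can be.

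We do not settle the space form conjecture, and we do not exclude compact quotients in any new signature. Our results concern the quantitative problem only.

\medskip

The article has three parts. The first gives upper bounds, the second gives constructions, and the third compares the two on classical spaces. We describe them in turn.

\subsection{Obstructions}
Let $\hd(\G)$ be the homological dimension of $\G$ over the field $\FF$ with two elements (Definition~\ref{def:hd}). It equals $n$ when $\G$ is the fundamental group of a closed aspherical $n$-manifold.

\begin{thm}\label{intro:main} (Theorem~\ref{thm:main})
Let $G$ be a connected linear semisimple Lie group and let $G/H$ be a reductive homogeneous space. Suppose that $w_j(N)\neq 0$. Then every torsion-free discrete subgroup $\G<G$ acting properly on $G/H$ satisfies
\[ \hd(\G)\leq d-j. \]
\end{thm}

\begin{remarks}
\noindent
\begin{enumerate}
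\item The group $\G$ is not assumed to be finitely generated, nor to satisfy any form of duality.
\item For a cocompact group the theorem says that $w(N)=1$, which is a consequence of \cite{KMT}. The relevance of the bundle $N$ is taken from that article, where the idea is in turn credited to Yoshino.
\item The proof uses the vanishing of $\Sq^j$ on classes of degree less than $j$, as in Thom's obstruction to embeddings \cite{Thom}. To have Steenrod squares available for arbitrary coefficient modules, we realize the coefficients as functions on a totally disconnected compact $\G$-space.
\end{enumerate}
\end{remarks}

For fundamental groups of nonpositively curved manifolds, finer invariants than Stiefel--Whitney classes can be used. Let $\mathfrak g=\mathfrak k\oplus\p$ and $\mathfrak h=\mathfrak k_H\oplus\p_H$ be the Cartan decompositions.

\begin{thm}\label{intro:odd} (Theorem~\ref{thm:odd})
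Let $\G$ be the fundamental group of a closed Riemannian $n$-manifold of nonpositive curvature. If $\G$ acts properly on $G/H$ through a homomorphism to $G$, then there is a continuous odd map
\[ \Sph^{n-1}\longrightarrow \p\moins \Ad(K)\p_H. \]
\end{thm}

Linear maps of this kind govern the tangential version of the problem, studied by Kobayashi and Yoshino \cite{KY}. The use of the involution on pairs of distant points is borrowed from Bestvina, Kapovich and Kleiner \cite{BKK}.

\subsection{Constructions}
The usual examples of proper actions on $\Hyp^{p,q}$ are lattices in subgroups of rank one. For a general $q$ one embeds $\OO(n,1)$ diagonally, using $q+1$ copies of $\RR^{n,1}$, and obtains the dimension $\lfloor p/(q+1)\rfloor$. We show that the loss can be made additive in $q$.

\begin{thm}\label{intro:large} (Theorem~\ref{thm:large})
Let $q\geq 1$ and $p\geq 2q+2$. Then $\SO_0(p,q+1)$ contains a Zariski dense subgroup which acts properly on $\Hyp^{p,q}$ and is a free product of finitely many copies of $\ZZ^{p-2q-1}$.
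\end{thm}

The free factors are unipotent. They are built from the multiplication of polynomials, the classical example of a nonsingular bilinear map \cite{Hopf}. What makes the corresponding unipotent isometries commute is the choice of the $L^2$ scalar product.

\subsection{Applications}
For a positive integer $a$ let $\nu(a)$ be its $2$-adic valuation. Writing $\nu(a)=4s+t$ with $0\leq t\leq 3$, the Hurwitz--Radon number of $a$ is $\hr(a)=8s+2^t$.

\subsubsection{Pseudo-Riemannian space forms}
For $p>q\geq 1$ let $D(p,q)$ be the maximum of $\hd(\G)$ over all torsion-free discrete subgroups $\G<\OO(p,q+1)$ acting properly on $\Hyp^{p,q}$, and set
\[ j(p,q)=\max\Big\{ j \;\Big|\; 0\leq j\leq q \text{ and } \binom pj \text{ is odd}\Big\}. \]

\begin{thm}\label{intro:space} (Theorem~\ref{thm:space})
For all $p>q\geq 1$,
\[ p-2q-1\leq D(p,q)\leq p-j(p,q). \]
The upper bound is attained in the following cases:
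\begin{enumerate}
\item $D(p,1)=2\lfloor p/2\rfloor$ and $D(p,3)=4\lfloor p/4\rfloor$.
\item $D(p,p-1)=2^{\nu(p)}$ if $16$ does not divide $p$.
\item $D(q+r,q)=r$ if $1\leq r\leq \hr(q)$ and $r<2^{\nu(q)}$.
\end{enumerate}
\end{thm}

Kobayashi's bound is therefore asymptotically sharp when $q$ is fixed and $p$ grows, whereas it can be far from sharp when $p$ is close to $q$. For example $D(p,p-1)=2$ for every $p\equiv 2 \pmod 4$.

\subsubsection{Hurwitz--Radon numbers}
Let $\Sph^m_\CC=\OO(m+1,\CC)/\OO(m,\CC)$ be the complex sphere.

\begin{thm}\label{intro:hr} (Theorem~\ref{thm:hr})
Let $n\geq 1$ and $p,m\geq 2$. There is a closed nonpositively curved $n$-manifold whose fundamental group acts properly
\begin{enumerate}
\item on $\Hyp^{p,p-1}$, through $\OO(p,p)$, if and only if $n\leq \hr(p)$;
\item on $\Sph^m_\CC$, through $\OO(m+1,\CC)$, if and only if $n\leq \hr(m+1)-1$.
\end{enumerate}
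\end{thm}

Kannaka and Tojo \cite{KaTo} relate Hurwitz--Radon numbers to proper actions of semisimple Lie groups. In Theorem~\ref{intro:hr} the action need not extend to a connected group. Bounds valid for all discrete groups on $\Sph^m_\CC$, on $\SL(m,\RR)/\SL(m-1,\RR)$ and on $\Sp(2m,\RR)/\Sp(2m-2,\RR)$ are given in Proposition~\ref{prop:other}.

\subsubsection{Anosov representations}
Theorem~\ref{intro:space} restricts the hyperbolic groups which admit an Anosov representation into $\OO(p,q+1)$ with respect to the stabilizer of a maximal isotropic subspace. For manifold groups it gives a lower bound for the codimension of the complement of the domain of discontinuity of \cite{GW} (Corollary~\ref{cor:anosov}). Dimension bounds for Anosov subgroups of $\SL(m,\RR)$ were obtained by Canary and Tsouvkas \cite{CT}.

\part{Obstructions}

\section{Definitions}
In this section we fix the notation and record two elementary facts about homological dimension.

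\subsection{Reductive homogeneous spaces}\label{sec:red}
Let $G$ be a connected linear semisimple Lie group with Cartan involution $\theta$. The group $K$ of fixed points of $\theta$ is compact and connected, and $\mathfrak g=\mathfrak k\oplus\p$. Let $H<G$ be a closed $\theta$-stable subgroup with finitely many connected components. We call $G/H$ a \emph{reductive homogeneous space}. With $K_H=K\cap H$ and $\p_H=\p\cap\mathfrak h$, the exponential map identifies $\p$ with $G/K$ and $\p_H$ with $H/K_H$. We set
\[ C=K/K_H,\qquad N=K\times_{K_H}(\p/\p_H),\qquad d=\dim\p-\dim\p_H,\qquad h=\dim\p_H. \]
The fiber of $N$ over $kK_H$ is $\p/\Ad(k)\p_H$. Since $K\times_{K_H}\p$ is a trivial bundle over $C$, the total Stiefel--Whitney classes satisfy
\begin{equation}\label{eq:inverse}
w(N)=w(K\times_{K_H}\p_H)^{-1}.
\end{equation}

\begin{example}\label{ex:hpq}
Let $p,q\geq1$, let $G=\SO_0(p,q+1)$ and let $H$ be the stabilizer of a line in the negative factor of $\RR^{p,q+1}=\RR^p\oplus\RR^{q+1}$, so that $G/H=\Hyp^{p,q}$. Then $C=\PP^q(\RR)$ and $\p=\Hom(\RR^{q+1},\RR^p)$. The subspace $\p_H$ consists of the maps vanishing on the chosen line. Hence $\Ad(K)\p_H$ is the set of non-injective maps, and the fiber of $N$ over a line $\ell$ is $\Hom(\ell,\RR^p)$. In particular $d=p$ and
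\[ w(N)=(1+x)^p\in \FF[x]/(x^{q+1})=H^*(\PP^q(\RR);\FF). \]
\end{example}

\subsection{Proper actions}\label{sec:proper}
A discrete group $\G$ acts properly on $G/H$ through $\rho:\G\to G$ if and only if, for every compact set $S\subset G$, only finitely many $\g\in\G$ satisfy $\rho(\g)\in SHS^{-1}$. This condition is unchanged if $\G$ is replaced by a finite index subgroup, or if $H$ is replaced by a closed subgroup of $G$ containing it cocompactly.

\subsection{Homological dimension}
\begin{defi}\label{def:hd}
The \emph{mod $2$ homological dimension} $\hd(\G)$ is the supremum of the integers $n$ such that $H_n(\G;A)\neq 0$ for some $\FF[\G]$-module $A$.
\end{defi}

By Shapiro's lemma, $\hd$ does not increase when one passes to a subgroup. It is finite for a torsion-free discrete subgroup of a semisimple Lie group with finite center and finitely many components, since such a group acts freely and properly on the symmetric space. For a compact space $\Omega$ we denote by $C(\Omega,\FF)$ the space of locally constant functions from $\Omega$ to $\FF$.

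\begin{lem}\label{lem:hd}
Suppose that $n=\hd(\G)$ is finite.
\begin{enumerate}
\item There is a totally disconnected compact Hausdorff $\G$-space $\Omega$ such that $H_n(\G;C(\Omega,\FF))\neq 0$.
\item Every finite index subgroup $\G'<\G$ satisfies $\hd(\G')=n$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $A$ with $H_n(\G;A)\neq 0$. As $H_{n+1}(\G;\cdot)$ vanishes on $\FF[\G]$-modules, the long exact sequence shows that $H_n(\G;A')\neq 0$ for every $\FF[\G]$-module $A'$ containing $A$. For the first statement take $\Omega=\Hom(A,\FF)$ with the topology of pointwise convergence; evaluation embeds $A$ in $C(\Omega,\FF)$. For the second, embed $A$ in the module coinduced from its restriction to $\G'$. As the index is finite, this module is also the induced one, so that its $n$-th homology is $H_n(\G';A)$.
\end{proof}

\section{Arbitrary discrete groups}\label{sec:main}
In this section we prove the general upper bound.

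\begin{thm}\label{thm:main}
Let $G/H$ be a reductive homogeneous space with $w_j(N)\neq 0$, and let $\G<G$ be a torsion-free discrete subgroup acting properly on $G/H$. Then $\hd(\G)\leq d-j$.
\end{thm}

We set $n=\hd(\G)$. We will construct a cohomology class $U$ of degree $d-n$ such that $\Sq^jU\neq 0$.

\subsection{Notation}
The group $\G$ acts freely and properly on $G/H$, on $G/K$ and on $G/K_H$. We obtain three manifolds
\[ M_0=\G\backslash G/H,\qquad B_0=\G\backslash G/K,\qquad E_0=\G\backslash G/K_H. \]
The projection $E_0\to M_0$ is a bundle with fiber $H/K_H$. The projection $E_0\to B_0$ is a bundle with fiber $C$ and structure group $K$. Let
\[ \mathcal V=(\G\backslash G)\times_{K_H}\p_H, \]
a vector bundle of rank $h$ over $E_0$, and put $\overline w=w(\mathcal V)^{-1}\in H^*(E_0;\FF)$. By \eqref{eq:inverse}, the restriction of $\overline w$ to each fiber $C$ is $w(N)$.

Let $\Omega$ be given by Lemma~\ref{lem:hd}, and set
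\[ M=\G\backslash(\Omega\times G/H),\qquad B=\G\backslash(\Omega\times G/K),\qquad E=\G\backslash(\Omega\times G/K_H). \]
These are locally compact Hausdorff spaces, fibered over $M_0$, $B_0$ and $E_0$ with fiber $\Omega$. The maps $E\to M$ and $\pi:E\to B$ are the pull-backs of the two bundles above. We keep the notation $\mathcal V$ and $\overline w$ for the pull-backs to $E$.

For the rest of this section $H^*_c$ denotes sheaf cohomology with compact supports and, unless another sheaf is indicated, with coefficients in $\FF$; see \cite{Bredon}. For a locally compact Hausdorff space it is the reduced \v Cech cohomology of the one-point compactification. It is thus a direct limit of cohomology groups of finite complexes, and it carries natural Steenrod squares. They satisfy the Cartan formula, and $\Sq^j$ vanishes on classes of degree less than $j$. We write $\Sq=\sum_i\Sq^i$.

\subsection{The fibration with contractible fibers}

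\begin{lem}\label{lem:thom}
There are isomorphisms $\Phi:H^i_c(M)\to H^{i+h}_c(E)$, $i\in\ZZ$, such that
\[ \Phi(\Sq\, U)=\overline w\cdot \Sq\,\Phi(U)\quad\text{for all } U\in H^*_c(M). \]
\end{lem}

\begin{proof}
Since $H/K_H$ is contractible, $E_0\to M_0$ has a smooth section $\sigma$. The preimage $\mathcal Q\subset\G\backslash G$ of $\sigma(M_0)$ is a principal $K_H$-bundle over $M_0$, and
\[ \sigma^*\mathcal V=\mathcal Q\times_{K_H}\p_H\longrightarrow E_0,\qquad [\G g,y]\longmapsto \G g\exp(y)K_H \]
is a diffeomorphism over $M_0$. Thus $E$ is the total space of a vector bundle of rank $h$ over $M$. The pull-back of this vector bundle to $E$ is isomorphic to $\mathcal V$, because $E_0$ deformation retracts onto $\sigma(M_0)$. Let $\Phi$ be its Thom isomorphism, the cup product with the Thom class $\tau$. Thom's formula $\Sq\,\tau=w(\mathcal V)\tau$ holds over $M_0$, hence over $M$ by naturality. The Cartan formula gives $\Sq\,\Phi(U)=w(\mathcal V)\cdot\Phi(\Sq\, U)$.
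\end{proof}

\subsection{The fibration with compact fibers}
Set $a_0=d+h-n$.

\begin{lem}\label{lem:bottom}
One has $H^a_c(B)=0$ for $a<a_0$, and $H^{a_0}_c(B)\neq 0$.
\end{lem}

\begin{proof}
The map $B\to B_0$ is proper. Its fiber $\Omega$ is compact and totally disconnected, so it has no cohomology in positive degree. Hence $H^a_c(B)$ is the compactly supported cohomology of $B_0$ with coefficients in the local system $C(\Omega,\FF)$. The manifold $B_0$ is aspherical, of dimension $d+h$, with fundamental group $\G$. By Poincar\'e duality with local coefficients in characteristic $2$,
\[ H^a_c(B)\cong H_{d+h-a}(\G;C(\Omega,\FF)). \]
The statement follows from the definition of $n$ and the choice of $\Omega$.
\end{proof}

\begin{lem}\label{lem:edge}
For every $j\geq 0$ there is a linear map
\[ \epsilon_j:H^{a_0+j}_c(E)\longrightarrow H^{a_0}_c(B)\otimes H^j(C;\FF) \]
such that, for $0\leq i\leq j$ and $V\in H^{a_0+i}_c(B)$,
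\[ \epsilon_j(\overline w_{j-i}\cdot\pi^*V)=\begin{cases} V\otimes w_j(N) & \text{if } i=0,\\ 0&\text{if } i>0.\end{cases} \]
\end{lem}

\begin{proof}
The structure group $K$ of $\pi$ is connected, so the sheaves $R^b\pi_*\FF$ are constant with stalk $H^b(C;\FF)$. The Leray spectral sequence of the proper map $\pi$ reads
\[ E_2^{a,b}=H^a_c(B)\otimes H^b(C;\FF)\ \Longrightarrow\ H^{a+b}_c(E). \]
By Lemma~\ref{lem:bottom} the columns $a<a_0$ vanish. Therefore all of $H^*_c(E)$ lies in filtration $a_0$, and no nonzero differential arrives in the column $a_0$. We define $\epsilon_j$ as the edge map
\[ H^{a_0+j}_c(E)\longrightarrow E_\infty^{a_0,j}\subset E_2^{a_0,j}. \]

This spectral sequence is a module over the Leray spectral sequence of $\pi$ without supports. The class $\pi^*V$ has filtration at least $a_0+i$, and so does its product with any class of $H^*(E;\FF)$. This settles the case $i>0$. For $i=0$, the image of $\overline w_j\cdot\pi^*V$ in $E_2^{a_0,j}$ is the product of $V\in E_2^{a_0,0}$ with the section of $R^j\pi_*\FF$ defined by $\overline w_j$. That section is the constant $w_j(N)$.
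\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Choose a nonzero class $V\in H^{a_0}_c(B)$, and set $U=\Phi^{-1}(\pi^*V)$. The degree of $U$ is $a_0-h=d-n$. By Lemma~\ref{lem:thom},
\[ \Phi(\Sq^jU)=\sum_{i=0}^j\overline w_{j-i}\cdot\pi^*\Sq^iV. \]
By Lemma~\ref{lem:edge}, the map $\epsilon_j$ sends the right-hand side to $V\otimes w_j(N)$, which is nonzero. Hence $\Sq^jU\neq 0$, and therefore $j\leq d-n$. \qed

\section{Fundamental groups}
We now turn to the obstruction for manifolds of nonpositive curvature.

\begin{thm}\label{thm:odd}
Let $\G$ be the fundamental group of a closed Riemannian $n$-manifold of nonpositive curvature, $n\geq1$, acting properly on $G/H$ through $\rho:\G\to G$. Then there is a continuous map $\eta:\Sph^{n-1}\to\p\moins\Ad(K)\p_H$ with $\eta(-v)=-\eta(v)$.
\end{thm}

\begin{proof}
Let $W$ be the universal cover of the manifold. Since $G/K$ is contractible, there is a continuous $\rho$-equivariant map $f:W\to G/K$. For $w,w'\in W$ let $g\in\exp(\p)$ be such that $gK$ is the midpoint of the geodesic segment joining $f(w)$ and $f(w')$. There is a unique $y=y(w,w')\in\p$ with
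\[ f(w)=g\exp(y)K,\qquad f(w')=g\exp(-y)K. \]
It depends continuously on $(w,w')$, and $y(w',w)=-y(w,w')$.

We claim that $y(w,w')\notin\Ad(K)\p_H$ when $w$ and $w'$ are far enough apart. Let $F\subset W$ be a compact set with $\G F=W$, and let $S\subset G$ be the preimage of $f(F)$. The set $S$ is compact and $SK=S$. If $w\in\g F$ and $w'\in\g'F$, then $g\exp(y)\in\rho(\g)S$ and $g\exp(-y)\in\rho(\g')S$. Therefore
\[ \rho(\g'^{-1}\g)\in S\exp(2y)S^{-1}. \]
If $y\in\Ad(K)\p_H$, then $\exp(2y)\in KHK$, and so $\rho(\g'^{-1}\g)\in SHS^{-1}$. By properness this leaves finitely many possibilities for $\g'^{-1}\g$, which bounds the distance between $w$ and $w'$. The claim follows.

Fix $w_0\in W$. For a unit vector $v\in T_{w_0}W$, the points $\exp_{w_0}(\pm Rv)$ are at distance $2R$, by the Cartan--Hadamard theorem. For large $R$ the map
\[ \eta(v)=y\big(\exp_{w_0}(Rv),\exp_{w_0}(-Rv)\big) \]
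has the required properties.
\end{proof}

\part{Constructions}

\section{Groups of rank one}\label{sec:rankone}
The examples of this section are classical, see \cite{Kulkarni,KY,KaTo}. We recall them because they show that the bounds of Part~1 are often attained.

Let $L<G$ be a closed connected $\theta$-stable subgroup, and set $\p_L=\p\cap\mathfrak l$. By Kobayashi's criterion \cite[Theorem~4.1]{Kob89}, $L$ acts properly on $G/H$ if and only if
\begin{equation}\label{eq:criterion}
\p_L\cap\Ad(K)\p_H=\{0\}.
\end{equation}
If $L$ is semisimple or isomorphic to $\RR$, it has a torsion-free uniform lattice \cite{Borel}. Such a lattice is the fundamental group of a closed nonpositively curved manifold of dimension $\dim\p_L$. For $\Hyp^{p,q}$, condition \eqref{eq:criterion} says that the nonzero elements of $\p_L\subset\Hom(\RR^{q+1},\RR^p)$ are injective.

By the theorem of Hurwitz and Radon, $\RR^a$ carries $\hr(a)-1$ anticommuting orthogonal complex structures $J_1,J_2,\dots$. Moreover, matrices $Y_1,\dots,Y_r\in\p$ with $Y_iY_j+Y_jY_i=2\delta_{ij}\mathrm{Id}$ generate a $\theta$-stable Lie algebra isomorphic to $\mathfrak{so}(r,1)$, whose intersection with $\p$ is the span of the $Y_i$.

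\begin{examples}\label{ex:rankone}
In each of the following cases \eqref{eq:criterion} holds.
\begin{enumerate}
\item\label{it:kul} The group $\SU(n,1)$ acts properly on $\Hyp^{p,1}$ for $p\geq 2n$, and $\Sp(n,1)$ acts properly on $\Hyp^{p,3}$ for $p\geq 4n$. Here $\p_L$ consists of the linear maps $\KK\to\KK^n$ over $\KK=\CC$ or $\HH$. Its dimension is $2n$ or $4n$.
\item\label{it:spin} For $1\leq r\leq\hr(a)$, set $I_1=\mathrm{Id}$ and $I_i=J_{i-1}$ for $2\leq i\leq r$. The matrices
\[ Y_i=\begin{pmatrix}0&I_i\\ I_i^t&0\end{pmatrix} \]
generate a copy of $\mathfrak{so}(r,1)$ in $\mathfrak{so}(a,a)$. Nontrivial linear combinations of the $I_i$ are invertible, so the corresponding group acts properly on $\Hyp^{a,a-1}$.
\item\label{it:sum} For $1\leq r\leq\hr(q)$, let $\mathfrak{so}(r,1)$ act on $\RR^{r,1}\oplus\RR^{q,q}$ by the sum of the standard representation and the representation in \eqref{it:spin}. A direct sum of injective maps is injective, so the corresponding group acts properly on $\Hyp^{q+r,q}$.
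\item\label{it:sphere} For $G=\SO(m+1,\CC)$ and $H=\SO(m,\CC)$, the space $\p$ is $\sqrt{-1}\,\mathfrak{so}(m+1)$, and $\Ad(K)\p_H$ is the set of its singular elements. For $1\leq r\leq\hr(m+1)-1$, the matrices $Y_i=\sqrt{-1}\,J_i$ generate a copy of $\mathfrak{so}(r,1)$ whose group acts properly on $\Sph^m_\CC$.
\end{enumerate}
\end{examples}

\section{Unipotent groups and their free products}
In this section we prove the following statement.

\begin{thm}\label{thm:large}
Let $q\geq 1$ and $p\geq 2q+2$, and set $r=p-2q-1$. Then $G=\SO_0(p,q+1)$ contains a Zariski dense subgroup which acts properly on $\Hyp^{p,q}$ and is a free product of finitely many copies of $\ZZ^r$.
\end{thm}

\subsection{A criterion for properness}
We fix a Euclidean norm on $\RR^{p,q+1}$. The choice does not affect the following statement.

\begin{lem}\label{lem:expand}
Let $\G<G$ be a subgroup and let $T\subset\RR^{p,q+1}$ be a subspace of dimension $q+1$. Suppose that, for every $R>0$, only finitely many $\g\in\G$ satisfy $|\g u|\leq R|u|$ for some nonzero $u\in T$. Then $\G$ is discrete and acts properly on $\Hyp^{p,q}$.
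\end{lem}

\begin{proof}
We may use the standard norm. The group $H$ of Example~\ref{ex:hpq} is contained in $\OO(p,q)\times\OO(1)$. By the Cartan decomposition, its elements have at most $q$ singular values larger than $1$. Hence each of them has norm at most $1$ on some subspace of codimension $q$. If $S\subset G$ is compact, there is thus a constant $R$ such that every element of $SHS^{-1}$ has norm at most $R$ on some subspace of codimension $q$. Such a subspace meets $T$ nontrivially. So $\G\cap SHS^{-1}$ is finite.
\end{proof}

\subsection{An abelian group}
Let $\mathcal P_i$ be the space of real polynomials in one variable of degree less than $i$, with the scalar product $\langle f,g\rangle=\int_0^1f(t)g(t)\,dt$. Consider
\[ \mathcal E=\mathcal P_{q+1}\oplus\mathcal P_{r+q}\oplus\mathcal P_{q+1},\qquad Q(a,y,z)=|y|^2+2\langle a,z\rangle. \]
The signature of $Q$ is $(r+2q+1,q+1)=(p,q+1)$, so we identify $\mathcal E$ with $\RR^{p,q+1}$. We give it the Euclidean norm $|(a,y,z)|^2=|a|^2+|y|^2+|z|^2$.

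For $x\in\mathcal P_r$ let $b_x:\mathcal P_{q+1}\to\mathcal P_{r+q}$ be the multiplication by $x$, and let $b_x^*$ be its adjoint. Define
\[ n_x(a,y,z)=\Big(a,\ y+b_xa,\ z-b_x^*y-\tfrac12 b_x^*b_xa\Big). \]

\begin{lem}
The map $x\mapsto n_x$ is an injective homomorphism from the additive group $\mathcal P_r\cong\RR^r$ to $G$.
\end{lem}

\begin{proof}
One has
\[ Q(n_x(a,y,z))=|y+b_xa|^2+2\langle a,z\rangle-2\langle b_xa,y\rangle-|b_xa|^2=Q(a,y,z). \]
The first two components of $n_xn_{x'}(a,y,z)$ and $n_{x+x'}(a,y,z)$ agree, and the third ones differ by $\frac12(b_{x'}^*b_x-b_x^*b_{x'})a$. This vanishes, because
\[ \langle b_x^*b_{x'}a,a'\rangle=\int_0^1 x(t)x'(t)a(t)a'(t)\,dt \]
is symmetric in $x$ and $x'$. So the map is a homomorphism. Its image is connected, hence contained in $G$. It is injective since $b_x\neq0$ for $x\neq 0$.
\end{proof}

Let $\mathcal C=\{u\in\mathcal E\moins\{0\}\mid Q(u)\leq 0\}$, a $G$-invariant cone. Let $\xi=\{(0,0,z)\}$, a maximal isotropic subspace. For $\varepsilon>0$ put
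\[ \mathcal U_\varepsilon=\{u=(a,y,z)\in\mathcal C\mid |a|<\varepsilon|u|\}. \]
On $\mathcal C$ one has $|y|^2\leq 2|a||z|$. Hence any neighborhood of $\PP(\xi)$ in $\PP(\mathcal E)$ contains the image of $\mathcal U_\varepsilon$ once $\varepsilon$ is small enough.

\begin{lem}\label{lem:ping}
Let $\varepsilon>0$ and $\kappa\geq 1$. There is $R\geq 2$ such that, if $|x|\geq R$ and $u\in\mathcal C\moins\mathcal U_\varepsilon$, then
\[ n_xu\in\mathcal U_\varepsilon\qquad\text{and}\qquad |n_xu|\geq\kappa|x||u|. \]
\end{lem}

\begin{proof}
A product of nonzero polynomials is nonzero. By compactness there are constants $c_1,c_2>0$ with $c_1|x||a|\leq|b_xa|\leq c_2|x||a|$. Let $u=(a,y,z)$ with $|u|=1$ and $|a|\geq\varepsilon$. The scalar product of $a$ with the third component of $n_xu$ is
\[ \langle a,z\rangle-\langle b_xa,y\rangle-\tfrac12|b_xa|^2. \]
Dividing its absolute value by $|a|$, we get
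\[ |n_xu|\geq\tfrac12c_1^2\varepsilon|x|^2-c_2|x|-1. \]
For large $|x|$ the right-hand side exceeds both $\kappa|x|$ and $1/\varepsilon$. The first component of $n_xu$ is still $a$, of norm at most $1$. Thus $n_xu\in\mathcal U_\varepsilon$.
\end{proof}

\subsection{Free products}
Let $\mathfrak u\subset\mathfrak g$ be the Lie algebra of $\{n_x\mid x\in\mathcal P_r\}$.

\begin{lem}\label{lem:generic}
There are $g_1,\dots,g_s\in G$ such that $\sum_i\Ad(g_i)\mathfrak u=\mathfrak g$, and $g_i\xi\cap g_j\xi=\{0\}$ for $i\neq j$.
\end{lem}

\begin{proof}
Since $p+q+1\geq 6$, the Lie algebra $\mathfrak g$ is simple. The conjugates of $\mathfrak u$ span a nonzero ideal, so finitely many of them, say $s$, span $\mathfrak g$.

In an orthogonal splitting $\RR^p\oplus\RR^{q+1}$ into a positive and a negative subspace, $\xi$ is the graph of an isometric embedding $A:\RR^{q+1}\to\RR^p$. As $p>q+1$, some element of $\SO(p)<G$ sends it to the graph of $-A$, which meets $\xi$ trivially.

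So each of the finitely many required conditions holds at some point of $G^s$. Each is the nonvanishing of some minor of a matrix depending analytically on $(g_1,\dots,g_s)$, hence holds on an open dense subset of the connected manifold $G^s$. They can therefore be satisfied simultaneously.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
We use the ping-pong argument. Take $g_1,\dots,g_s$ as in Lemma~\ref{lem:generic}, and let $T\subset\mathcal E$ be a negative definite subspace of dimension $q+1$. The compact sets $\PP(T),\PP(g_1\xi),\dots,\PP(g_s\xi)$ are pairwise disjoint. Hence, for small $\varepsilon$, so are the subsets $T\moins\{0\},g_1\mathcal U_\varepsilon,\dots,g_s\mathcal U_\varepsilon$ of $\mathcal C$.

Apply Lemma~\ref{lem:ping} with $\kappa=\max_i\|g_i\|\|g_i^{-1}\|$, and choose a lattice $\Delta\subset\mathcal P_r$ whose nonzero elements have norm at least $R$. For $x\in\Delta\moins\{0\}$, the element $g_in_xg_i^{-1}$ maps $\mathcal C\moins g_i\mathcal U_\varepsilon$ into $g_i\mathcal U_\varepsilon$, and multiplies the norm of each vector of the former set by at least $|x|$. Consider a reduced word
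\[ \g=(g_{i_1}n_{x_1}g_{i_1}^{-1})\cdots(g_{i_l}n_{x_l}g_{i_l}^{-1}),\qquad x_t\in\Delta\moins\{0\},\quad i_t\neq i_{t+1}. \]
By induction on $l\geq1$, for every nonzero $u\in T$ we have $\g u\in g_{i_1}\mathcal U_\varepsilon$ and
\[ |\g u|\geq|x_1|\cdots|x_l|\,|u|. \]
In particular $\g\neq 1$. So the group $\G$ generated by the subgroups $\{g_in_xg_i^{-1}\mid x\in\Delta\}$ is their free product. Since each $|x_t|$ is at least $2$, only finitely many reduced words have $|x_1|\cdots|x_l|$ below a given bound. By Lemma~\ref{lem:expand}, $\G$ is discrete and acts properly on $\Hyp^{p,q}$.

Finally, $x\mapsto n_x$ is polynomial and $\Delta$ is Zariski dense in $\mathcal P_r$. The Zariski closure of $\G$ therefore contains $g_in_xg_i^{-1}$ for all $x\in\mathcal P_r$. Its Lie algebra contains $\sum_i\Ad(g_i)\mathfrak u=\mathfrak g$.
\end{proof}

\part{Applications}

\section{Pseudo-Riemannian space forms}
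We now put the two previous parts together. We use Lucas's theorem: $\binom pj$ is odd if and only if every power of $2$ occurring in the binary expansion of $j$ also occurs in that of $p$. In particular,
\begin{equation}\label{eq:lucas}
\max\Big\{j<p\;\Big|\;\binom pj\text{ is odd}\Big\}=p-2^{\nu(p)}.
\end{equation}

\subsection{The maximal dimension}
The numbers $D(p,q)$ and $j(p,q)$ were defined in the introduction.

\begin{thm}\label{thm:space}
For all $p>q\geq 1$ one has $p-2q-1\leq D(p,q)\leq p-j(p,q)$. Moreover:
\begin{enumerate}
\item $D(p,1)=2\lfloor p/2\rfloor$ and $D(p,3)=4\lfloor p/4\rfloor$.
\item $D(p,p-1)=2^{\nu(p)}$ if $16$ does not divide $p$.
\item $D(q+r,q)=r$ if $1\leq r\leq\hr(q)$ and $r<2^{\nu(q)}$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma~\ref{lem:hd} it suffices to consider subgroups of $\SO_0(p,q+1)$. The upper bound follows from Theorem~\ref{thm:main} and Example~\ref{ex:hpq}. The lower bound is trivial for $p\leq 2q+1$. Otherwise it follows from Theorem~\ref{thm:large}, since the group constructed there is torsion-free and contains $\ZZ^{p-2q-1}$.For (1), Lucas's theorem shows that $j(p,1)$ and $j(p,3)$ are the residues of $p$ modulo $2$ and $4$. The resulting bounds are attained by lattices in the groups of Examples~\ref{ex:rankone}.\eqref{it:kul}.

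For (2), the upper bound is $2^{\nu(p)}$ by \eqref{eq:lucas}. It equals $\hr(p)$ when $\nu(p)\leq3$, and is then attained in Examples~\ref{ex:rankone}.\eqref{it:spin}.

For (3), the binary expansions of $q$ and $r$ have no term in common. Hence $j(q+r,q)=q$ and the upper bound is $r$. It is attained in Examples~\ref{ex:rankone}.\eqref{it:sum}.
\end{proof}

\begin{remark}
Let $\KK$ be $\CC$ or $\HH$, and let $e=\dim_\RR\KK$. For the space of negative lines in $\KK^{p,q+1}$, with $G=\SU(p,q+1)$ or $\Sp(p,q+1)$, the computation of Example~\ref{ex:hpq} gives $C=\PP^q(\KK)$, $d=ep$ and $w(N)=(1+x)^p$ with $x$ of degree $e$. Thus torsion-free subgroups acting properly satisfy $\hd(\G)\leq e\,(p-j(p,q))$.
\end{remark}

\subsection{Hurwitz--Radon numbers}
Let $\lambda$ be the tautological line bundle over $\PP^{n-1}(\RR)$. Adams's computation of the real $K$-theory of projective spaces \cite[Theorem~7.4]{Adams} shows that $\lambda^{\oplus a}$ is stably trivial only if $n\leq\hr(a)$. The columns of a continuous odd map $\Sph^{n-1}\to\GL(a,\RR)$ are everywhere independent sections of $\lambda^{\oplus a}$. So the existence of such a map implies $n\leq\hr(a)$.

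\begin{thm}\label{thm:hr}
Let $n\geq 1$ and $p,m\geq 2$. There is a closed nonpositively curved $n$-manifold whose fundamental group acts properly
\begin{enumerate}
\item on $\Hyp^{p,p-1}$, through $\OO(p,p)$, if and only if $n\leq \hr(p)$;
\item on $\Sph^m_\CC$, through $\OO(m+1,\CC)$, if and only if $n\leq \hr(m+1)-1$.
\end{enumerate}
\end{thm}

\begin{proof}
Existence follows from Examples~\ref{ex:rankone}.\eqref{it:spin} and \ref{ex:rankone}.\eqref{it:sphere}. For the converse, pass to a finite cover, so that the action goes through the identity component, and apply Theorem~\ref{thm:odd}.

In the first case we get an odd map $\Sph^{n-1}\to\GL(p,\RR)$, so $n\leq\hr(p)$.

In the second case we get an odd map $\eta$ from $\Sph^{n-1}$ to the invertible real skew-symmetric matrices of size $m+1$. Extend it to a continuous map on $\RR^n$ which is positively homogeneous of degree one. A real skew-symmetric matrix has no nonzero real eigenvalue. Therefore $(t,v)\mapsto t\,\mathrm{Id}+\eta(v)$ is an odd map from $\Sph^n\subset\RR\oplus\RR^n$ to $\GL(m+1,\RR)$, and $n+1\leq\hr(m+1)$.
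\end{proof}

\section{Other homogeneous spaces}
For the three families below, Kobayashi's bound $d$ equals $m$, $m$ and $2m$ respectively. The existence problem for compact quotients was completed in \cite{KT,KMT}. Theorem~\ref{thm:main} replaces $d$ by a bound which depends only on a $2$-adic valuation.

\begin{prop}\label{prop:other}
Let $m\geq 2$, and let $\G<G$ be a torsion-free discrete subgroup acting properly on $G/H$.
\begin{enumerate}
\item If $G/H=\SO(m+1,\CC)/\SO(m,\CC)$, then $\hd(\G)\leq 2^{\nu(m+1)}-1$. This is optimal if $16$ does not divide $m+1$.
\item If $G/H=\SL(m,\RR)/\SL(m-1,\RR)$, then $\hd(\G)\leq 2^{\nu(m)}$. This is optimal if $4$ does not divide $m$.
\item If $G/H=\Sp(2m,\RR)/\Sp(2m-2,\RR)$, then $\hd(\G)\leq 2^{\nu(m)+1}$. This is optimal if $m$ is odd.
\end{enumerate}
\end{prop}

\begin{proof}
By Section~\ref{sec:proper} we may enlarge $H$ by a compact group. We do so in order to make $C$ a projective space.

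In (1), replace $H$ by the stabilizer of the last coordinate line. Then $C=\PP^m(\RR)$, and the fiber of $N$ over $\ell$ is $\Hom(\ell,\ell^\perp)$. Thus $N$ is the tangent bundle, $d=m$ and $w(N)=(1+x)^{m+1}$.

In (2), replace $H$ by the group of block diagonal matrices in $\SL(m,\RR)$ with blocks of sizes $m-1$ and $1$, the latter being $\pm1$. The space $\p$ consists of the traceless symmetric matrices, and $\p_H$ of those vanishing on the last coordinate line. Hence $C=\PP^{m-1}(\RR)$, the fiber of $N$ over $\ell$ is $\Hom(\ell,\RR^m)$, $d=m$ and $w(N)=(1+x)^m$.

In (3), replace $H$ by $\Sp(2m-2,\RR)\times\SO(2)$. As a module over $K=\mathrm U(m)$, the space $\p$ is that of complex symmetric bilinear forms on $\CC^m$, and $\p_H$ consists of the forms whose kernel contains the last coordinate line. Hence $C=\PP^{m-1}(\CC)$, the fiber of $N$ over $\ell$ is $\Hom_\CC(\ell,(\CC^m)^*)$, $d=2m$ and $w(N)=(1+x)^m$ with $x$ of degree $2$.

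The three bounds now follow from Theorem~\ref{thm:main} and \eqref{eq:lucas}.

Optimality in (1) is trivial for even $m$ and follows from Examples~\ref{ex:rankone}.\eqref{it:sphere} for odd $m$. In (2) and (3), the set $\Ad(K)\p_H$ consists of the degenerate elements of $\p$. In (2) with $m$ odd, apply \eqref{eq:criterion} to the one-parameter group generated by an invertible traceless diagonal matrix. In the remaining cases the bound is $2$, and we apply \eqref{eq:criterion} to $\SL(2,\RR)$ acting by a sum of copies of its standard representation.
\end{proof}

\section{Anosov representations}
Let $p>q+1\geq 2$, and let $Q_1<\OO(p,q+1)$ be the stabilizer of a maximal isotropic subspace. Let $\rho:\G\to\OO(p,q+1)$ be a $Q_1$-Anosov representation of a word hyperbolic group, with boundary map $\xi_\rho$. The domain of discontinuity of \cite[Section~8]{GW} is the complement, in the space of isotropic lines, of
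\[ K_\rho=\bigcup_{t\in\partial_\infty\G}\PP(\xi_\rho(t)). \]
It is shown there that $K_\rho$ has codimension $p-\vcd(\G)$, and that the $(q+1)$-st singular value of $\rho(\g)$ tends to infinity with $\g$.

\begin{cor}\label{cor:anosov}
Let $\rho$ be as above, with $\G$ torsion-free. Then $\hd(\G)\leq p-j(p,q)$. If $\G$ is the fundamental group of a closed aspherical manifold, then $K_\rho$ has codimension at least $j(p,q)$.
\end{cor}

\begin{proof}
As in the proof of Lemma~\ref{lem:expand}, the $(q+1)$-st singular value is bounded on $SHS^{-1}$ for each compact set $S$. Hence $\G$ acts properly on $\Hyp^{p,q}$, and $\rho$ is injective because $\G$ is torsion-free. The first statement follows from Theorem~\ref{thm:space}. For the second, note that $\vcd(\G)$ and $\hd(\G)$ both equal the dimension of the manifold.
\end{proof}

\begin{remark}
The groups of Theorem~\ref{thm:large} contain $\ZZ^2$ as soon as $p\geq 2q+3$, so they are not word hyperbolic. We do not know whether, for a fixed $q\notin\{1,3\}$ and large $p$, the group $\OO(p,q+1)$ has $Q_1$-Anosov subgroups of dimension $p-o(p)$.
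\end{remark}

\end{document}
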